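\documentclass[aps,pre,preprint,showkeys,nofootinbib,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ii}{{\rm i}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{The lifetime of normal diffusion in the presence of accelerator modes:\\ The $K^2$ law for the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, up to logarithmic factors, how long the momentum of the standard map is guaranteed to diffuse normally at large kick parameter $K$. For uniformly distributed initial conditions we prove that the root mean square momentum change after $n$ kicks is $K[n/2-(n-2)J_2(K)]^{1/2}+O(n\ln^4K)$, for all $n\ge2$ and all sufficiently large $K$. No noise is added and no parameter values are excluded. The momentum distribution is asymptotically Gaussian for $1\ll n\ll K^2/\ln^6K$, whereas the range previously proved was $n\ll K^{1/4}$. The time scale $K^2$ for the variance is optimal: in the period 1 accelerator mode intervals, away from three exceptional points, the diffusion exponent changes from 1 to 2 on this scale. We also show that accelerator modes of all periods together contribute at most $O(n^2\ln^8K)$ to the variance.
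\end{abstract}

\keywords{Standard map, accelerator modes, diffusion exponent, central limit theorem}
\maketitle

\section{Introduction}

The statistical description of the standard map began with Chirikov \cite{C79}. Treating successive kicks as independent, he obtained a momentum variance $K^2n/2$ after $n$ kicks of strength $K$. Oscillating corrections were derived by Rechester and White \cite{RW}, who added noise to the map, and by Cary, Meiss and Bhattacharjee \cite{CMB}. Chirikov also found the main obstruction to this picture, the accelerator modes. These are islands on which the momentum grows linearly in time. Karney, Rechester and White \cite{KRW} evaluated their contribution to the transport and reduced the nearby motion to a quadratic map. Miguel, Sim\'o and Vieiro \cite{MSV} studied this reduction, and the resulting islands of area of order $K^{-2}$, in detail.

Manos and Robnik \cite{MR} surveyed the diffusion exponent $\mu$ numerically for $K\le70$, using $n=5000$ kicks. They found plateaus with $\mu\approx1$, interrupted by peaks at the accelerator modes, and fitted the peak heights by $2.416K^{-0.196}$. Harsoula and Contopoulos \cite{HC} pointed out that these heights are transient, since an accelerating island of any positive area eventually forces $\mu=2$. They also gave evidence that such islands occur in every interval of $K$. The question is therefore \emph{when} normal diffusion ends. The known islands suggest a time of order $K^2$. To prove that it cannot end earlier, one must control all the remaining orbits, including sticky ones and islands of arbitrary period.

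Rigorous results have stayed far below this time. Duarte \cite{Du} proved that elliptic orbits are abundant at large $K$. Positivity of the metric entropy was announced only recently \cite{OA}, followed by a quantitative version due to Slijep\v{c}evi\'c \cite{Sl}; these works concern Lyapunov exponents rather than transport. Blumenthal \cite{Bl} obtained finite-time decay of correlations. The strongest result on diffusion known to us is that of Blumenthal, De Simoi and Zhang \cite{BDZ}. For $C^1$ functions of the angle they bound the correlation at lag $n$ by $O(K^{-1/2}+nK^{-3/4})$, and prove a central limit theorem for $n\ll K^{1/4}$.

Here we raise the exponent $1/4$ to $2$ for the momentum. We also obtain a formula for the variance with an error bound valid at all times, and show that the exponent $2$ is optimal for it. Like Ref.~\cite{BDZ}, we follow densities along expanding curves. The gain has three sources. We discard a set of area only $O(K^{-2}\ln^3K)$ at each kick. We bound the mean of the next kick, given the past, by a quantity that does not grow with time. Finally, we recover the discarded orbits by cutting them into pieces to which the same bounds apply.

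Section~\ref{sec:model} fixes the notation. Section~\ref{sec:methods} develops the estimates on densities and correlations. In Sec.~\ref{sec:res} we state and prove the theorems, and in Sec.~\ref{sec:conc} we compare them with the numerical findings and describe what remains open.

\section{The model}\label{sec:model}

We use the standard map in the form
\begin{equation}
\theta_{n+1}=\theta_n+P_n,\qquad P_{n+1}=P_n+K\sin\theta_{n+1},
\end{equation}
with $\theta\in\T=\mathbb{R}/2\pi\mathbb{Z}$ and $P\in\mathbb{R}$. The initial point is uniform on $[0,2\pi)^2$. Averages are written $\av{X}$, and $\av{X;E}$ is the average of $X$ times the indicator of $E$. The momentum change is
\begin{equation}
\Delta P=P_n-P_0=KS_n,\qquad S_n=\sum_{j=1}^n\sin\theta_j,
\end{equation}
and we put $S_j=0$ for $j\le0$. The \emph{diffusion exponent} $\mu$ is the slope of $\ln\av{(\Delta P)^2}$ against $\ln n$, and the \emph{effective diffusion constant} is $D_{\rm eff}=\av{(\Delta P)^2}/n$.

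The angles obey
\begin{equation}\label{rec}
\theta_{j+1}=f(\theta_j)-\theta_{j-1},\qquad f(\theta)=2\theta+K\sin\theta .
\end{equation}
By area preservation, $(\theta_j,\theta_{j+1})$ is uniform on $\T^2$ for every $j\in\mathbb{Z}$, and any such pair can serve as coordinates. The mean of $\cos f$ is the Bessel function $J_2(K)=O(K^{-1/2})$. Hence
\begin{equation}\label{corr}
\av{\sin^2\theta_j}=\tfrac12,\quad \av{\sin\theta_j\sin\theta_{j+1}}=0,\quad \av{\sin\theta_{j-1}\sin\theta_{j+1}}=-\tfrac12J_2(K).
\end{equation}

Throughout, $K$ exceeds a sufficiently large absolute constant. The letters $C,c$ and the symbol $O$ stand for positive constants independent of $K$ and of all times. We set
\begin{equation}
\lambda=\ln K,\qquad L=\lceil2\lambda\rceil,\qquad \ell=3L^2,\qquad \varepsilon=\lambda^3/K .
\end{equation}
The local stretching factor is $a(\theta)=f'(\theta)=2+K\cos\theta$, and $a_j=a(\theta_j)$. For every $\alpha>0$ the set $\{|a|\le\alpha\}$ is covered by two arcs of total length at most $C\alpha/K$. Summing over dyadic ranges of $|a|$ gives
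\begin{equation}\label{elem}
\int_{|a|\ge\alpha}\frac{K}{a^2}\,d\theta\le\frac C\alpha,\qquad \int_{|a|\ge1/K}\frac{d\theta}{|a|}\le\frac{C\lambda}K .
\end{equation}

\section{Methods of analysis}\label{sec:methods}

\subsection{Expansion and integration by parts}

Call the time $j$ \emph{bad} if $|a_{j-1}a_j|<8\lambda^2$. Conditions on such products go back to Worpitzky's criterion for continued fractions \cite{Wall}, and related two-step critical sets are used in work on Fermi acceleration \cite{Fermi}. Since $\theta_{j-1}$ and $\theta_j$ are independent, the probability of a bad time is
\begin{equation}\label{p}
p\le \frac{C}{K^2}+\frac{C\lambda^2}{K}\int_{|a|\ge1/K}\frac{d\theta}{|a|}\le \frac{C\lambda^3}{K^2}.
\end{equation}

Fix a smooth function $b:\mathbb{R}\to[0,1]$ that vanishes on $[-1,1]$ and equals 1 outside $(-2,2)$. Define the cutoffs
\begin{equation}
b_j(\alpha)=b(a_j/\alpha),\qquad W_i=\prod_{-\ell<j\le i}b\Big(\frac{a_{j-1}a_j}{4\lambda^2}\Big),
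\end{equation}
where empty products equal 1. Thus $W_i=1$ if no time in $(-\ell,i]$ is bad. For $i\ge-\ell$ let
\[
R_i=\{|a_{j-1}a_j|\ge4\lambda^2\text{ for }-\ell<j\le i\},\qquad E_i=R_i\cap\{|a_i|\ge\lambda\}.
\]
The weight $W_i$ vanishes outside $R_i$. On $E_i$ we have $|a_j|\ge1/K$ for $-\ell\le j\le i$.

Let $\partial_t$ be the derivative with respect to $t=\theta_{-\ell}$ at fixed $\theta_{-\ell-1}$. Put
\begin{equation}
u_j=\partial_t\theta_j,\qquad d_{j,i}=\frac{K|u_j|}{|a_j|\,|u_{i+1}|}.
\end{equation}
Sums over $j$ start at $-\ell$ unless stated otherwise.

\begin{lemma}\label{l1}
On $E_i$, for $-\ell\le j\le i$, we have $|u_{i+1}|\ge(\lambda/2)^{i-j+1}|u_j|>0$ and
\begin{align}
d_{j,i}&\le\frac{2K(2/\lambda)^{i-j}}{|a_j|\max(|a_j|,\lambda)},\label{d1}\\
d_{j,i}&\le\frac{4K(2/\lambda)^{i-j-1}}{a_j^2\,|a_{j+1}|}\qquad(j<i).\label{d2}
\end{align}
Moreover $|\partial_t(1/u_{i+1})|\le3\sum_{j\le i}d_{j,i}$.
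\end{lemma}

\begin{proof}
We have $u_{j+1}=a_ju_j-u_{j-1}$, with $u_{-\ell-1}=0$ and $u_{-\ell}=1$. Therefore $u_{j+1}=a_j\zeta_ju_j$, where
\[
\zeta_{-\ell}=1,\qquad \zeta_j=1-(a_{j-1}a_j\zeta_{j-1})^{-1}.
\]
By induction $\zeta_j\in[3/4,5/4]$. Group the factors of $a_j\cdots a_i$ in pairs from the left. Only $a_i$ can be left over, so $|a_j\cdots a_i|\ge\lambda^{i-j+1}$. This proves the expansion bound. Applying it after separating zero, one or two initial factors gives Eqs.~(\ref{d1}) and (\ref{d2}).

Differentiating the recursion for $\zeta_j$ gives
\[
|\partial_t\ln\zeta_j|\le\tfrac12\big(|\partial_t\ln|a_{j-1}||+|\partial_t\ln|a_j||+|\partial_t\ln\zeta_{j-1}|\big).
\]
Hence $\sum_{j\le i}|\partial_t\ln\zeta_j|\le2\sum_{j\le i}|\partial_t\ln|a_j||$. The last claim follows from $u_{i+1}=\prod_{j\le i}a_j\zeta_j$ and $|\partial_t\ln|a_j||\le K|u_j|/|a_j|$.
\end{proof}

An \emph{amplitude at time $i$} is a smooth function $A(\theta_{-\ell},\dots,\theta_i)$ that vanishes outside $E_i$. We write $\partial_jA$ for its partial derivatives, with the angles regarded as independent variables. Along orbits we define $\D_iA=\partial_t(A/u_{i+1})$, which vanishes off the support of $A$. By Lemma~\ref{l1},
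\begin{equation}\label{DA}
|\D_iA|\le\sum_{j\le i}\Big(3|A|+\frac{|a_j|}{K}|\partial_jA|\Big)d_{j,i}.
\end{equation}
Each cutoff factor above has $\partial_j$-derivative at most $CK/|a_j|$ in modulus, because $xb'(x)$ is bounded. Each angle will occur in only a bounded number of these factors. In the $j$th term of Eq.~(\ref{DA}) we may therefore keep the cutoffs that involve only angles before time $j$, and replace the others by a constant times the indicator of their support.

Let $\rho_A$ be the density of $\theta_{i+1}$ weighted by $A$, so that $\av{A\,g(\theta_{i+1})}=\int\rho_A\,g$. It is smooth, as one sees in the coordinates $(\theta_i,\theta_{i+1})$. For smooth periodic $g$, integration by parts in $t$ gives
\begin{equation}\label{ibp}
\av{A\,g'(\theta_{i+1})}=-\av{g(\theta_{i+1})\,\D_iA}.
\end{equation}
Thus $\rho_A'$ is the density of $\theta_{i+1}$ weighted by $\D_iA$. For $A\ge0$ and any arc $J\ni y$ it follows that
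\begin{equation}\label{loc}
\rho_A(y)\le|J|^{-1}\av{A;\theta_{i+1}\in J}+\av{|\D_iA|;\theta_{i+1}\in J}.
\end{equation}

\subsection{The distribution of one angle}

For the rest of this section fix an integer $1\le n\le\varepsilon^{-2}$, and put
\begin{equation}
s=(n\ell)^{-1/2},\qquad h_j=\cosh(sS_j)\quad(j\le n).
\end{equation}
Since $s\min(n,\ell)\le1$, we have $h_i\le e\,h_j$ when $|i-j|\le\ell$. In all cases $h_i\le e^{|i-j|}h_j$. Fix $0\le k<n$. Lemmas~\ref{l2}--\ref{l4} are proved under the hypothesis
\begin{equation}\label{hyp}
\av{W_jh_j}\le2\qquad\text{for all }j\le k,
\end{equation}
which Lemma~\ref{l5} then establishes by induction on $k$. The first step is a variation estimate in the spirit of Lasota and Yorke \cite{LY}.

\begin{lemma}\label{l2}
Let $A_i=W_i\,b_i(\lambda)\,h_i$. For $-\ell\le i\le k$ and $\alpha>0$ we have $\rho_{A_i}\le1$ and
\begin{gather}
\av{W_{i-1}h_i;R_i,\,|a_i|\le\alpha}\le C\alpha/K,\label{one}\\
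\sum_{j\le i}\av{W_{j-1}h_i\,d_{j,i};E_i}\le C.\label{var}
\end{gather}
\end{lemma}

\begin{proof}
Let $B=\max(1,\max_{i\le k}\sup\rho_{A_i})$, which is finite. We first prove Eq.~(\ref{one}) with $CB$ in place of $C$. For $i\le0$ it holds because $h_i=1$ and $\theta_i$ is uniform.

Let $i\ge1$. Where $|a_{i-1}|\ge2\lambda$ we have $W_{i-1}h_i\le eA_{i-1}$, and this part contributes at most $CB\alpha/K$. Where $|a_{i-1}|<2\lambda$, the condition $R_i$ forces $|a_i|>2\lambda$ and $|a_{i-2}|>2\lambda$. This second part is thus empty unless $\alpha>2\lambda$. In that case it contributes at most
\[
e\av{A_{i-2};|a_{i-1}|<2\lambda}\le CB\lambda/K\le CB\alpha/K .
\]

Now insert Eq.~(\ref{d1}) in the sum (\ref{var}), use $h_i\le e^{i-j}h_j$, and split $|a_j|\ge1/K$ into dyadic ranges $[\alpha,2\alpha)$. By the bound just proved, one range contributes at most
\[
CB\,(2e/\lambda)^{i-j}/\max(\alpha,\lambda).
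\]
There are $O(\lambda)$ ranges below $\lambda$, and they are absent for $j=i$. The sum (\ref{var}) is therefore at most
\[
CB/\lambda+CB\sum_{j<i}(2e/\lambda)^{i-j}\le CB/\lambda .
\]
By Eq.~(\ref{DA}), $\av{|\D_iA_i|}\le CB/\lambda$ as well. Equation~(\ref{loc}) with $J=\T$ and the hypothesis (\ref{hyp}) give $\rho_{A_i}\le1/\pi+CB/\lambda$. For large $K$ this forces $B=1$.
\end{proof}

\subsection{The distribution of two consecutive angles}

During the last $\ell$ kicks we use a stronger cutoff. Put $m=k-\ell$ and, for $m\le i\le k$,
\begin{equation}
V_i=W_m\prod_{j=m}^ib_j(3\lambda),\qquad U_i=h_mV_i .
\end{equation}
On the support of $V_i$ we have $W_i=W_m$ and $b_i(\lambda)=1$. Hence $U_i\le eA_i$ and
\begin{equation}\label{marg}
\rho_{U_i}\le e .
\end{equation}
Regard $U_i$ as a function of the coordinates $(\theta_i,\theta_{i+1})=(x,y)$, and define
\begin{equation}
\sigma_i(I,y)=\frac1{4\pi^2}\int_IU_i\,dx,\qquad q_i(\delta)=\sup_{|I|=\delta,\ y}\frac{\sigma_i(I,y)}\delta ,
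\end{equation}
where the supremum is over arcs $I$. We use the lengths $\delta=2\pi,\pi,\pi/2,\dots,\delta_*$, ending with $\delta_*\in[\lambda/K,2\lambda/K)$. This takes at most $L$ halvings. Put $Q_i=q_i(\delta_*)$. Then $q_i(\delta)\le Q_i$, and Eq.~(\ref{marg}) gives $q_i(2\pi)\le1$ and $Q_i\le K$.

By Eq.~(\ref{rec}), $\theta_{j+1}\in J$ is equivalent to $\theta_{j-1}\in f(\theta_j)-J$. For $m<j\le k$, an arc $J$ and a function $v\ge0$, we therefore have
\begin{equation}\label{back}
\av{U_{j-1}v(\theta_j);\theta_{j+1}\in J}=\int v(x)\,\sigma_{j-1}\big(f(x)-J,x\big)\,dx\le|J|\,q_{j-1}(|J|)\int v .
\end{equation}
Covering $\{|a|\le\alpha\}$ by arcs of length $\delta_*$, we obtain
\begin{equation}\label{two}
\av{U_{j-1}v(\theta_j);|a_{j+1}|\le\alpha}\le CQ_{j-1}\frac\alpha K\int v\qquad(\alpha\ge\lambda).
\end{equation}

We next refine Eq.~(\ref{DA}). For $m<i\le k$, call an amplitude \emph{admissible} if it has the form $A=HV_i$, with $H=H(\theta_{-\ell},\dots,\theta_i)$ satisfying $|H|\le Ch_m$ and $|\partial_jH|\le Ch_mK/|a_j|$. Let $F_i=R_m\cap\{|a_j|\ge3\lambda\text{ for }m\le j\le i\}$, a subset of $E_m\cap E_i$. On the support of an admissible $A$,
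\begin{equation}\label{adm}
|\D_iA|\le CU_{i-1}\frac K{a_i^2}+CY_i,
\end{equation}
where
\[
Y_i=\mathbf 1_{F_i}\Big(\sum_{j\le m}W_{j-1}h_m\,d_{j,i}+\sum_{m<j<i}U_{j-1}\,d_{j,i}\Big).
\]
In the first sum $d_{j,i}\le(2/\lambda)^{i-m}d_{j,m}$, so Eq.~(\ref{var}) applies. In the second sum we use Eq.~(\ref{d2}), and then Eq.~(\ref{two}) with $v=Ka^{-2}\mathbf 1_{\{|a|\ge\lambda\}}$ on each of the $O(\lambda)$ dyadic ranges of $|a_{j+1}|$. Since $\int v\le C/\lambda$,
\[
\av{Y_i}\le C(2/\lambda)^{i-m}+\frac CK\sum_{m<j<i}(2/\lambda)^{i-j-1}Q_{j-1}.
\]
We have $(2/\lambda)^{L-1}\le1/K$ and $Q_j\le K$. Consequently
\begin{equation}\label{Y}
\av{Y_i}\le\frac CK\Big(1+\max_{i-L\le j<i}Q_j\Big)\qquad(i\ge m+L).
\end{equation}

\begin{lemma}\label{l3}
$Q_i\le C$ for $k-L^2\le i\le k$.
\end{lemma}

\begin{proof}
We compare the length $\delta$ at time $i$ with the length $2\delta$ at time $i-1$. Let $i\ge m+L$, $\delta_*\le\delta\le\pi$ and $\alpha=(K\delta)^{1/2}$. Let $I$ be an arc of length $\delta$, and $J\ni y$ an arc of length $2\delta$. Choose a smooth $\psi$ with
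\[
\mathbf 1_I\le\psi\le1,\qquad \int\psi\le\delta(1+1/\alpha),\qquad \int|\psi'|\le2 .
\]
For $A=U_i\,b_i(\alpha)\,\psi(\theta_i)$ we have
\[
\sigma_i(I,y)\le\rho_A(y)+\sigma_i(\{|a|\le2\alpha\},y).
\]
The last term vanishes if $2\alpha<3\lambda$. Otherwise it is at most $CQ_i\alpha/K=CQ_i\delta/\alpha$.

The amplitude $U_ib_i(\alpha)$ is admissible. Including the derivative of $\psi$, we get
\[
|\D_iA|\le CU_{i-1}v(\theta_i)+CY_i,\qquad v=\Big(\frac K{a^2}+\frac{|\psi'|}{|a|}\Big)\mathbf 1_{\{|a|\ge\alpha\}},
\]
and $\int v\le C/\alpha$ by Eq.~(\ref{elem}). Equations~(\ref{loc}) and (\ref{back}) now give
\[
\rho_A(y)\le\delta(1+1/\alpha)\,q_{i-1}(2\delta)+CQ_{i-1}\delta/\alpha+C\av{Y_i}.
\]
Dividing by $\delta$ and using Eq.~(\ref{Y}), we find
\begin{equation}
q_i(\delta)\le q_{i-1}(2\delta)+\frac C{\sqrt{K\delta}}\Big(1+\max_{i-L\le j\le i}Q_j\Big).
\end{equation}
The coefficient of $q_{i-1}$ is exactly 1, and the factors $(K\delta)^{-1/2}$ have sum $O(\lambda^{-1/2})$. Iterating from $\delta_*$ up to $2\pi$ therefore gives, for large $K$,
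\[
Q_i\le2+\tfrac12\max_{i-2L\le j\le i}Q_j\qquad(i\ge m+2L).
\]
The quantities $X_r=\max\{Q_i:m+2Lr\le i\le k\}$ thus satisfy $X_0\le K$ and $X_{r+1}\le2+X_r/2$. Hence $X_L\le4+2^{-L}K\le5$. Since $m+2L^2=k-L^2$, this is the claim.
\end{proof}

\subsection{Loss of memory}

A single stationary phase estimate gains a factor $K^{-1/2}$. To reach times near $K^2$ we need this gain twice, and Lemma~\ref{l3} makes that possible.

\begin{lemma}\label{l4}
Let $G(\theta_1,\dots,\theta_k)$ be smooth, with $|G|\le3h_k$ and $|\partial_jG|\le3h_k$ for all $j$. Then
\begin{equation}\label{mem1}
|\av{W_kG\,e^{\ii r\theta_{k+1}}}|\le CK^{-1/2}\qquad(r=\pm1,\pm2).
\end{equation}
If $G$ does not depend on $\theta_{k-1}$ and $\theta_k$, then
\begin{equation}\label{mem2}
|\av{W_kG\,e^{\pm\ii\theta_{k+1}}}|\le C\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
For $m\le i\le k$, the weights $W_k$ and $V_i$ are at most $W_m$. Both equal $W_m$ unless $|a_j|<6\lambda$ for some $j\in[m,k]$. Consider the first such $j$. If $j=m$, Eq.~(\ref{one}) applies. If $j>m$, then $W_mh_m\le eA_{j-1}$ and we use $\rho_{A_{j-1}}\le1$. In either case the average of $W_mh_m$ over this event is $O(\lambda/K)$. Summing over $j$,
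\begin{equation}\label{swap}
\av{|G|\,|W_k-V_i|}\le C\ell\lambda/K\le C\varepsilon .
\end{equation}

Put $\kappa=K^{1/2}$ and $\beta_i=b_i(\kappa)$, and let $k-2\le i\le k$. For admissible $A$, Eqs.~(\ref{adm}), (\ref{Y}) and Lemma~\ref{l3} give
\begin{equation}\label{adm2}
\av{|\D_iA|}\le C\av{U_{i-1}Ka_i^{-2};\,\mathrm{supp}\,A}+C/K .
\end{equation}
If $A$ contains the factor $\beta_i$, the right side is $O(1/\kappa)$, by Eqs.~(\ref{elem}) and (\ref{marg}). Equation~(\ref{marg}) also gives $\av{U_{i-1};|a_i|\le2\kappa}\le C/\kappa$. Suppose that $G$ involves no angle after time $i$. Splitting $1=\beta_i+(1-\beta_i)$ and applying Eq.~(\ref{ibp}) to the first part, we get
\begin{equation}\label{half}
|\av{GV_i\,e^{\ii r\theta_{i+1}}}|\le C/\kappa .
\end{equation}
The case $i=k$, with Eq.~(\ref{swap}), proves Eq.~(\ref{mem1}).

For Eq.~(\ref{mem2}) it suffices, by conjugation, to take the plus sign. By Eq.~(\ref{swap}) the average equals $T_1+T_2+T_3+O(\varepsilon)$, where
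\begin{align*}
T_1&=\av{GV_{k-1}\beta_{k-1}\,e^{\ii\theta_{k+1}}},\\
T_2&=\av{GV_k(1-\beta_{k-1})(1-\beta_k)\,e^{\ii\theta_{k+1}}},\\
T_3&=\av{GV_k(1-\beta_{k-1})\beta_k\,e^{\ii\theta_{k+1}}}.
\end{align*}
We show that each term is $O(1/K)$.

By Eq.~(\ref{rec}), $T_1=\av{Ae^{\ii f(\theta_k)}}$, where $A=GV_{k-1}\beta_{k-1}e^{-\ii\theta_{k-1}}$ is admissible at time $k-1$. The circle splits into a bounded number of arcs, on each of which $f'$ is monotone and either $|f'|\ge K/2$ or $|f''|\ge K/2$. By van der Corput's lemma \cite{St}, the integral of $e^{\ii f}$ over any arc is $O(1/\kappa)$. Thus $e^{\ii f}=g_0+g'$, with a constant $g_0$ and a periodic $g$ that are both $O(1/\kappa)$. Equation~(\ref{ibp}) gives
\[
|T_1|\le\frac C\kappa\big(|\av A|+\av{|\D_{k-1}A|}\big).
\]
The second average is $O(1/\kappa)$, as noted after Eq.~(\ref{adm2}). In the first, $V_{k-1}\beta_{k-1}$ differs from $V_{k-2}$ only where $|a_{k-1}|\le2\kappa$. Replacing it by $V_{k-2}$ costs $O(1/\kappa)$, and then Eq.~(\ref{half}) applies with $i=k-2$. Hence $|T_1|\le C/K$.

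For the other two terms, Eq.~(\ref{two}) and Lemma~\ref{l3} give
\[
\av{U_{k-2};|a_{k-1}|\le2\kappa,\ |a_k|\le\alpha}\le C\kappa\alpha/K^2\qquad(\alpha\ge\kappa).
\]
Taking $\alpha=2\kappa$ shows that $|T_2|\le C/K$. Finally, by Eqs.~(\ref{ibp}) and (\ref{adm2}),
\[
|T_3|\le\frac CK+C\sum_{\alpha=\kappa,2\kappa,4\kappa,\dots}\frac K{\alpha^2}\,\frac{\kappa\alpha}{K^2}\le\frac CK .\qedhere
\]
\end{proof}

\begin{lemma}\label{l5}
The hypothesis (\ref{hyp}) holds for all $k\le n$. In particular,
\begin{equation}\label{tail}
\av{W_k;|S_k|>10\lambda\sqrt{n\ell}}\le4K^{-10}\qquad(k\le n\le\varepsilon^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis is trivial for $k=0$. Assume it for some $k<n$. For $0\le j\le k$,
\[
h_{j+1}=h_j+s\sinh(sS_{j-2})\sin\theta_{j+1}+O(s^2h_j).
\]
Use $W_{j+1}\le W_j$, and apply Eq.~(\ref{mem2}) at time $j$ with $G=\sinh(sS_{j-2})$. This gives $\av{W_{j+1}h_{j+1}}\le\av{W_jh_j}+C(s^2+s\varepsilon)$. Summing over $j$,
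\[
\av{W_{k+1}h_{k+1}}\le1+Cn(s^2+s\varepsilon)\le1+C\ell^{-1/2}\le2 .
\]
This closes the induction. Equation~(\ref{tail}) is Markov's inequality.
\end{proof}

\section{Results: the variance, the momentum distribution and the crossover to ballistic transport}\label{sec:res}

We begin with the variance, where the orbits removed by the cutoffs must be put back.

\begin{theorem}\label{t1}
There are absolute constants $K_0$ and $C$ such that, for all $K\ge K_0$ and all $n\ge2$,
\begin{equation}\label{main}
\Big|\av{(\Delta P)^2}^{1/2}-K\Big[\frac n2-(n-2)J_2(K)\Big]^{1/2}\Big|\le Cn\ln^4K .
\end{equation}
\end{theorem}

\begin{proof}
Put $\Sigma_n=n/2-(n-2)J_2(K)$, which lies in $[n/4,n]$. Suppose first that $n\le\varepsilon^{-2}$.

\emph{Retained orbits.} Write $\av{W_nS_n^2}$ as a telescoping sum over $0\le k<n$, using
\begin{align*}
W_{k+1}S_{k+1}^2-W_kS_k^2={}&W_k\big[\sin^2\theta_{k+1}+2(S_k-S_{k-2})\sin\theta_{k+1}\big]\\
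&+2W_kS_{k-2}\sin\theta_{k+1}-(W_k-W_{k+1})S_{k+1}^2 .
\end{align*}
The square bracket is bounded, so dropping its factor $W_k$ costs $O((n+\ell)p)$. By Eq.~(\ref{corr}), the averages of the brackets sum to $\Sigma_n$. The next term has average $O(\varepsilon\sqrt{n\ell})$, by Eq.~(\ref{mem2}) with $G=sS_{k-2}$. The last term vanishes unless $k+1$ is bad. By Eq.~(\ref{tail}), its average is $O(\lambda^4np+n^2K^{-10})$. Thus
\begin{equation}\label{good}
|\av{W_nS_n^2}-\Sigma_n|\le C\lambda\varepsilon n^{3/2}+C\lambda^4n(n+\ell)p .
\end{equation}

\emph{Removed orbits.} Let $N$ be the number of bad times in $[1,n]$, so that $\av N=np$. The other times form at most $N+1$ runs of consecutive integers.

Consider a fixed interval of $r>\ell$ times in $[1,n]$. Shift it to $(-\ell,r-\ell]$ by stationarity, and apply Eq.~(\ref{tail}) with both $k$ and $n$ replaced by $r-\ell$. The probability that the interval has no bad time, and that the sum of $\sin\theta_j$ over it exceeds $\ell+10\lambda\sqrt{r\ell}$ in modulus, is at most $4K^{-10}$. For $r\le\ell$ the sum is always at most $r\le\sqrt{r\ell}$.

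There are at most $n^2$ intervals. Outside a set of probability $4n^2K^{-10}$, every run of length $r$ therefore contributes at most $C\lambda^2\sqrt r$. There the Cauchy--Schwarz inequality and $N\le n$ give
\[
|S_n|\le N+C\lambda^2\sqrt{(N+1)n}\le C\lambda^2\sqrt{(N+1)n}.
\]
On the exceptional set we use $|S_n|\le n\le K^2$. Since $\av{(1-W_n)(N+1)}\le(2n+\ell)p$,
\begin{equation}\label{badp}
\av{(1-W_n)S_n^2}\le C\lambda^4n(n+\ell)p+4K^{-2}.
\end{equation}
This step assumes nothing about how the bad times cluster, so it covers islands and sticky orbits alike.

\emph{Conclusion.} By Eq.~(\ref{p}), $\lambda^4p\le C\lambda\varepsilon^2$. Also $\varepsilon(n+\ell)\le2\sqrt n$. Equations~(\ref{good}) and (\ref{badp}) thus give $|\av{S_n^2}-\Sigma_n|\le C\lambda\varepsilon n^{3/2}$, and hence
\[
|\av{S_n^2}^{1/2}-\Sigma_n^{1/2}|\le C\lambda\varepsilon n .
\]
As $K\lambda\varepsilon=\lambda^4$, this is Eq.~(\ref{main}).

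If $n>\varepsilon^{-2}$, cut $S_n$ into $O(n\varepsilon^2)$ blocks of length at most $\varepsilon^{-2}$. By stationarity and the case just proved, each block has root mean square $O(\lambda/\varepsilon)$. The triangle inequality gives $\av{S_n^2}^{1/2}\le C\lambda\varepsilon n$. Since $\Sigma_n^{1/2}\le\varepsilon n$, Eq.~(\ref{main}) holds again.
\end{proof}

Squaring Eq.~(\ref{main}) gives, for $2\le n\le K^2/\ln^8K$,
\begin{equation}\label{Deff}
D_{\rm eff}=\frac{K^2}2\Big[1-2\Big(1-\frac2n\Big)J_2(K)+O\Big(\frac{\sqrt n\,\ln^4K}K\Big)\Big].
\end{equation}
Chirikov's value is therefore asymptotically exact for $n\ll K^2/\ln^8K$. For $n\ll K/\ln^8K$ the error is also smaller than the amplitude $K^{-1/2}$ of the Bessel term. This proves the leading Rechester--White oscillation on that time scale, without noise.

Theorem~\ref{t1} also has a consequence at infinite time. By Birkhoff's theorem, the mean acceleration $\Gamma=\lim_{n\to\infty}\Delta P/n$ exists almost everywhere.

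\begin{corollary}\label{c1}
For $K\ge K_0$ we have $\av{\Gamma^2}\le C\ln^8K$. For every $\eta>0$, the orbits with $|\Gamma|\ge\eta K$ occupy a fraction at most $C\eta^{-2}K^{-2}\ln^8K$ of the phase space.
\end{corollary}

\begin{proof}
Divide Eq.~(\ref{main}) by $n$, let $n\to\infty$ using bounded convergence, and apply Chebyshev's inequality.
\end{proof}

We turn to the shape of the momentum distribution.

\begin{theorem}\label{t2}
Let $K\to\infty$ and $n\to\infty$ with $nK^{-2}\ln^6K\to0$. Then $\Delta P/(K\sqrt{n/2})$ converges in distribution to a standard Gaussian variable.
\end{theorem}

\begin{proof}
The assumption says that $n\varepsilon^2\to0$. For $0<|\tau|\le1$ let $\Phi_k=\av{W_ke^{\ii\tau S_k}}$. For $0\le k<n$, Taylor's formula gives
\[
\Phi_{k+1}=\Big\langle W_ke^{\ii\tau S_k}\Big(1-\frac{\tau^2}4+\ii\tau\sin\theta_{k+1}+\frac{\tau^2}4\cos2\theta_{k+1}\Big)\Big\rangle+O(|\tau|^3+p).
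\]
The cosine term is $O(\tau^2K^{-1/2})$ by Eq.~(\ref{mem1}). In the sine term write $e^{\ii\tau S_k}=e^{\ii\tau S_{k-2}}+\tau G$, where $|G|\le2$ and $|\partial_jG|\le2$. Apply Eq.~(\ref{mem2}) to the first summand and Eq.~(\ref{mem1}) to the second. The result is
\[
\Phi_{k+1}=(1-\tau^2/4)\Phi_k+O(|\tau|^3+\tau^2K^{-1/2}+|\tau|\varepsilon+p).
\]
Moreover $|\Phi_0-1|\le\ell p$ and $|\Phi_n-\av{e^{\ii\tau S_n}}|\le(n+\ell)p$. Take $\tau=\xi\sqrt{2/n}$ with $\xi\ne0$ fixed, and iterate:
\[
\av{e^{\ii\tau S_n}}=\Big(1-\frac{\xi^2}{2n}\Big)^n+O_\xi\big(n^{-1/2}+K^{-1/2}+\varepsilon\sqrt n+(n+\ell)p\big).
\]
The right side tends to $e^{-\xi^2/2}$, and L\'evy's continuity theorem applies.
\end{proof}

Reference~\cite{BDZ} was motivated by the slow-fast map
\begin{equation}
(x,z)\mapsto\big(x+\eta^{-\gamma}\sin2\pi x+\eta^{-1-\gamma}z \bmod 1,\ z+\eta\sin2\pi x\big).
\end{equation}
The following limit is proved there for $\gamma>8$. We obtain it for every exponent above the value $\gamma=1$ that arises in scattering by resonance.

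\begin{corollary}
Let $\gamma>1$, and let $(x_0,z_0)$ be uniform on the product of the circle with a fixed interval. For $n=\lfloor\eta^{-2}\rfloor$ and $\eta\to0$, the increment $z_n-z_0$ converges in distribution to a centered Gaussian of variance $1/2$.
\end{corollary}

\begin{proof}
We use the reduction of Ref.~\cite{BDZ}. The angles $\theta_{j+1}=2\pi x_j$ satisfy Eq.~(\ref{rec}) with $K=2\pi\eta^{-\gamma}$, and $z_n-z_0=\eta S_n$. Since $\theta_1-\theta_0=2\pi\eta^{-1-\gamma}z_0$ modulo $2\pi$, the law of $(\theta_0,\theta_1)$ tends to the uniform one in total variation. Finally $n$ is of order $K^{2/\gamma}$, so Theorem~\ref{t2} applies.
\end{proof}

It remains to show that the time scale in Theorem~\ref{t1} cannot be improved. We parametrize the stability intervals of the period 1 accelerator modes by
\begin{equation}\label{win}
K^2=(2\pi w)^2+\omega^2,\qquad w=1,2,\dots,\qquad0<\omega<4 .
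\end{equation}
Let the \emph{crossover time} $n_*(K)$ be the first $n$ at which $D_{\rm eff}\ge K^2$, twice Chirikov's value, with $n_*=\infty$ if there is none.

\begin{theorem}\label{t3}
For all large $K$ we have $n_*(K)\ge cK^2/\ln^8K$. Let $\Omega$ be a compact subset of $(0,4)\setminus\{2,\frac52,3\}$. For large $K$ of the form (\ref{win}) with $\omega\in\Omega$, we also have $n_*(K)\le C_\Omega K^2$. As $K\to\infty$ through these values, with $n=\lceil K^x\rceil$ and $x>0$ fixed,
\begin{equation}\label{law}
\frac{\ln\av{(\Delta P)^2}}{\ln K}\longrightarrow
\begin{cases}2+x,&x\le2,\\ 2x,&x\ge2.\end{cases}
\end{equation}
\end{theorem}

\begin{proof}
The first claim follows from Eq.~(\ref{Deff}). For the others we need a lower bound on the island area. It comes from the known reduction to the H\'enon map \cite{KRW,MSV}, which we recall.

Define $\theta_*$ by $K\sin\theta_*=2\pi w$ and $K\cos\theta_*=-\omega$, and put $\theta_j=\theta_*+\xi_j/(\pi w)$. After subtraction of $2\pi w$, Eq.~(\ref{rec}) becomes
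\[
\xi_{j+1}+\xi_{j-1}=(2-\omega)\xi_j-\xi_j^2+O(w^{-2}).
\]
The error is an analytic function of $\xi_j$, and is uniform on bounded complex sets. The limiting map has an elliptic fixed point with rotation angle $\nu$, where $\cos\nu=1-\omega/2$. There is no resonance of order at most four when $\omega\ne2,3$.

To find the twist, insert
\[
\xi_j=2r\cos j\tilde\nu+r^2(c_0+2c_2\cos2j\tilde\nu)+\cdots
\]
in the limiting recurrence. The second order gives $c_0=-2/\omega$ and $c_2=1/[\omega(3-\omega)]$. The third order gives
\[
\cos\tilde\nu-\cos\nu=-(c_0+c_2)r^2+\dots=\frac{5-2\omega}{\omega(3-\omega)}\,r^2+\cdots .
\]
The first Birkhoff coefficient is thus nonzero on $\Omega$. By Moser's twist theorem \cite{SM}, such a fixed point is surrounded by invariant curves that persist under small analytic area preserving perturbations. By compactness of $\Omega$, for all large $w$ there is an invariant disc in the $(\xi_0,\xi_1)$ plane, of uniformly bounded diameter and of area at least $c_\Omega$.

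This disc has probability at least $c_\Omega K^{-2}$. On it $K\sin\theta_j=2\pi w+O(1/w)\ge K/2$ for all $j$. Therefore
\begin{equation}\label{low}
\av{(\Delta P)^2}\ge c_\Omega n^2\qquad\text{for all }n,
\end{equation}
which gives $n_*\le C_\Omega K^2$. For $x<2$, Eq.~(\ref{law}) follows from Eq.~(\ref{Deff}). For $x\ge2$ it follows from Eq.~(\ref{low}) and the bound $\av{(\Delta P)^2}\le Cn^2\ln^8K$ given by Theorem~\ref{t1}.
\end{proof}

The same island shows that the power $K^{-2}$ in Corollary~\ref{c1} is optimal.

\section{Discussion and conclusions}\label{sec:conc}

Our central result is Eq.~(\ref{main}). At every large $K$, everything that causes anomalous transport changes the root mean square momentum by at most $O(\ln^4K)$ per kick. A single period 1 accelerator island already produces a growth of order one per kick. Up to logarithms, therefore, no combination of higher period modes and sticky layers can end normal diffusion sooner than Chirikov's islands do.

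Equation~(\ref{law}) gives the large $K$ form of the peaks of $\mu(K)$ found in Ref.~\cite{MR}. The exponent is governed by $\ln n/\ln K$. Measured between the times $K^{x_1}$ and $K^{x_2}$, it tends to 1 if $x_1<x_2\le2$, and to 2 if $2\le x_1<x_2$. In this limit an intermediate value arises only from a fit across the crossover. For a fixed range of $n$, Eq.~(\ref{Deff}) gives $\mu=1+O(K^{-1/2})$ even at the peaks, so the fitted power law of Ref.~\cite{MR} does not continue to large $K$. Similarly, Theorem~\ref{t2} excludes a non-Gaussian L\'evy limit for $n\ll K^2/\ln^6K$. The fading of the peaks near $K=70$ at $n=5000\approx70^2$ is consistent with the $K^2$ law. This comparison is only qualitative: we have not computed $K_0$, and the proof requires it to be far larger than 70.

Several questions remain open. We do not expect the powers of $\ln K$ to be optimal. Outside the accelerator mode intervals, normal diffusion may last much longer than $K^2$. Inside them, the Gaussian shape may outlive the linear growth of the variance, because the islands carry little probability. Finally, our estimates do not determine the exponent of the chaotic sea alone as $n\to\infty$ at fixed $K$.

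\begin{thebibliography}{99}
\bibitem{C79} B. V. Chirikov, Phys. Rep. \textbf{52}, 263 (1979).
\bibitem{RW} A. B. Rechester and R. B. White, Phys. Rev. Lett. \textbf{44}, 1586 (1980).
\bibitem{CMB} J. R. Cary, J. D. Meiss, and A. Bhattacharjee, Phys. Rev. A \textbf{23}, 2744 (1981).
\bibitem{KRW} C. F. F. Karney, A. B. Rechester, and R. B. White, Physica D \textbf{4}, 425 (1982).
\bibitem{MSV} N. Miguel, C. Sim\'o, and A. Vieiro, Regul. Chaotic Dyn. \textbf{18}, 469 (2013); Found. Comput. Math. \textbf{15}, 89 (2015).
\bibitem{MR} T. Manos and M. Robnik, \emph{Survey on the role of accelerator modes for anomalous diffusion: The case of the standard map}, arXiv:1309.7793.
\bibitem{HC} M. Harsoula and G. Contopoulos, \emph{Global and local diffusion in the standard map}, arXiv:1807.06320.
\bibitem{Du} P. Duarte, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{11}, 359 (1994).
\bibitem{OA} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint (2026), github.com/openai/math.
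\bibitem{Sl} S. Slijep\v{c}evi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.
\bibitem{Bl} A. Blumenthal, \emph{Statistical properties for compositions of standard maps with increasing coefficient}, arXiv:1710.09058.
\bibitem{BDZ} A. Blumenthal, J. De Simoi, and K. Zhang, \emph{Diffusion limit for a slow-fast standard map}, arXiv:1806.06398.
\bibitem{Wall} H. S. Wall, \emph{Analytic Theory of Continued Fractions} (Van Nostrand, New York, 1948).
\bibitem{Fermi} D. Dolgopyat, Discrete Contin. Dyn. Syst. \textbf{22}, 165 (2008); J. De Simoi, \emph{Fermi acceleration in anti-integrable limits of the standard map}, arXiv:1204.5667.
\bibitem{LY} A. Lasota and J. A. Yorke, Trans. Amer. Math. Soc. \textbf{186}, 481 (1973).
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis} (Princeton University Press, Princeton, 1993), Chap.~VIII.
\bibitem{SM} C. L. Siegel and J. K. Moser, \emph{Lectures on Celestial Mechanics} (Springer, Berlin, 1971), Secs.~32--34.
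\end{thebibliography}

\end{document}
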